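\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Kob}{\mathcal K}
\newcommand{\Hs}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\les}{\lesssim}

\title[The lifespan for Dirichlet-wave equations]{Concerning the exact order of the lifespan for nonlinear Dirichlet-wave equations in $4$-dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The goal of this paper is to find, up to a constant factor, how long small solutions of quadratic wave equations last outside an obstacle in $\R^4$. Du, Metcalfe, Sogge and Zhou \cite{DMSZ} proved two theorems in this setting. The first is the obstacle version of the Strauss conjecture: small solutions of $\square u=|u|^\sigma$ outside a nontrapping obstacle are global if $\sigma>2$ (see also \cite{HMSSZ}). The second says that, for a quadratic quasilinear equation outside a star-shaped obstacle, data of size $\ep$ give a solution up to time $\exp(c/\ep)$. We settle the endpoint $\sigma=2$ of the first theorem and obtain the optimal time in the second. In both cases the time is comparable to
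\begin{equation}\label{Lam}
\Lambda_\ep=\ep^{-4}\exp\bigl(S_0\ep^{-2}+S_1\ep^{-1}\bigr).
\end{equation}
The constants $S_0$ and $S_1$ depend on the obstacle, the equation and the data. The power $-4$ depends on none of them.

In Minkowski space, H\"ormander's bound $\exp(c/\ep)$ \cite{H} was improved to $\exp(c/\ep^2)$ by Li and Zhou \cite{LZ}; see also Lindblad and Sogge \cite{LS}. Zha and Zhou \cite{ZZ} extended this to star-shaped obstacles. Helms and Metcalfe \cite{HM} obtained $\exp(c/\ep)$ whenever the local energy decays faster than $t^{-2}$, with a loss of derivatives. Metcalfe and Sogge \cite{MS} proved global existence outside star-shaped obstacles when the nonlinearity has no $u^2$ term. Upper bounds $\exp(C/\ep^2)$ for $\square u=u^2$, under sign conditions on the data, are due to Takamura and Wakasa \cite{TW} and, outside a ball, to Sobajima and Wakasa \cite{SW}. These results determine the logarithm of the lifespan up to a constant factor. We determine it up to a bounded additive error.

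We turn to the statements. Throughout, $\Kob\subset\{x\in\R^4:|x|<1\}$ is compact, possibly empty, and has smooth boundary. The domain $\Omega=\R^4\setminus\Kob$ is connected, and solutions are real valued.

\begin{theorem}\label{thm1}
Let $\Kob$ be nontrapping, and let $f,g\in C_0^\infty(\Omega)$ be not both zero. Let $T_\ep$ be the lifespan of the smooth solution of
\[
\square u=|u|^2,\qquad u|_{\partial\Kob}=0,\qquad (u,\partial_tu)|_{t=0}=(\ep f,\ep g).
\]
Then there are $S_0>0$, $S_1\in\R$ and $C$ such that $C^{-1}\Lambda_\ep\le T_\ep\le C\Lambda_\ep$ for all small $\ep>0$.
\end{theorem}

Our second result concerns
\begin{equation}\label{eq}
\begin{cases}
\square u=Q(u,u',u'')=A(u,u')+\sum_{0\le j,k\le4}b^{jk}(u,u')\partial_j\partial_ku,\\
u|_{\partial\Kob}=0,\qquad (u,\partial_tu)|_{t=0}=(f_\ep,g_\ep).
\end{cases}
\end{equation}
Here $u'$ is the space-time gradient, $A$ and $b^{jk}=b^{kj}$ are smooth, $A=O(u^2+|u'|^2)$ near the origin, and $b^{jk}(0,0)=0$. The data are smooth, vanish for $|x|>R$, and satisfy the compatibility conditions to infinite order. We write $Q_2$ for the quadratic part of $Q$, and $a$ for the coefficient of $u^2$ in it.

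About the obstacle we assume only that, for some $D$,
\begin{equation}\label{led}
\sum_{|\alpha|\le1}\|\partial^\alpha h(t)\|_{L^2(|x|<10)}\les(1+t)^{-3/2}\sum_{|\alpha|\le D}\|\partial^\alpha h'(0)\|_{L^2}
\end{equation}
for all smooth Dirichlet solutions of $\square h=0$ with data supported in $|x|\le10$. This holds for nontrapping obstacles \cite{Me,Ra}, and it asks for less decay than \cite{HM}.

For the sharp result we suppose that, in every $C^k$ norm,
\begin{equation}\label{data}
(f_\ep,g_\ep)=\ep(f,g)+\ep^2(\tilde f,\tilde g)+O(\ep^3).
\end{equation}
Let $u_L$ be the Dirichlet solution of $\square u_L=0$ with data $(f,g)$. We shall see that the limit
\[
m_0(\omega)=\lim_{t\to\infty}\int_1^\infty Q_2(u_L,u_L',u_L'')(t,r\omega)\,r^3dr
\]
exists in $\Hs=H^4(S^3)$. Put $B=\sqrt{1-\Delta_{S^3}}$, which equals $j+1$ on spherical harmonics of degree $j$. Let $S(m)\in(0,\infty]$ be the lifespan in $\Hs$ of the solution of
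\begin{equation}\label{ric}
\partial_\tau n=(B^{-1}n)^2,\qquad n(0)=m.
\end{equation}

Higher order terms in $Q$ can prevent a solution that has become large from blowing up. For instance, the lifespan $T_\ep$ is infinite if $Q=\sin^2u$. We therefore also consider the time for which $u$ stays small,
\[
T_\ep^\delta=\sup\Bigl\{T<T_\ep:\ \sum_{1\le|\alpha|\le4}\|\partial^\alpha u(t)\|_{L^2(\Omega)}\le\delta\ \text{ for }0\le t\le T\Bigr\}.
\]

\begin{theorem}\label{thm2}
Assume \eqref{led}.

{\rm(i)} There are $N$ and $c,\ep_0>0$, depending only on $\Kob$, $Q$ and $R$, with the following property. If $\|f_\ep\|_{H^{N+1}}+\|g_\ep\|_{H^N}\le\ep\le\ep_0$, then $T_\ep\ge\exp(c/\ep^2)$. If also $a=0$, then $T_\ep=\infty$.

{\rm(ii)} Assume \eqref{data}, and that $S_0=S(am_0/2)$ is finite. Then there are $S_1\in\R$, $\delta>0$ and $C$, independent of $\ep$, such that
\[
C^{-1}\Lambda_\ep\le T_\ep^\delta\le C\Lambda_\ep
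\]
for all small $\ep$. If $aQ\ge c_0u^2$ identically for some $c_0>0$, the same bounds hold for $T_\ep$.

{\rm(iii)} One has $S_0<\infty$ whenever $am_0$ is positive somewhere. If $a\ne0$, there are $f,g\in C_0^\infty(\Omega)$ for which this happens. If $Q=u^2$, it happens whenever $(f,g)\neq0$.
\end{theorem}

Thus H\"ormander's condition $a=0$ is necessary, as well as sufficient, for all small solutions to stay small forever. Neither theorem was, to our knowledge, in the literature even for $\Kob=\emptyset$.

The idea of reading the lifespan off an asymptotic equation goes back to John and H\"ormander in two and three dimensions (see \cite{H2}), where sharpness was shown by Alinhac (see \cite{Al}). Here the asymptotic equation is \eqref{ric}, with $\tau=\log(t-|x|)$. After collecting linear estimates in \S2, we show in \S3 that every solution of \eqref{ric} that blows up approaches, after normalization, a conformal image of a constant. In \S4 we reduce \eqref{eq} to a Volterra equation. In \S5 this gives \eqref{ric} together with a cubic correction, and the correction produces the factor $\ep^{-4}$.

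\section{Main estimates}

Let $r=|x|$ and $q=t-r$. We take $R\ge2$ and translate time so that the data are given at $t_0=R+1$. All space-time functions in our estimates then vanish for $q\le1$. As in \cite{DMSZ}, $Z$ denotes the space-time translations and the spatial rotations, and we put $|h|_k=\sum_{|\alpha|\le k}|Z^\alpha h|$. A norm without subscript is that of the algebra $\Hs\subset C^2(S^3)$, or the operator norm on it.

For $q\ge1$ we use the weights
\[
w=\jr^{-1}(tq)^{-1/2},\qquad w_0=\jr^{-1/2}t^{-1}q^{-1/2},\qquad w_1=(\jr q)^{-3/2}.
\]
Since $t\les\jr q$,
\begin{equation}\label{wts}
w_0^2\les w_1\les w_0\les w\les t^{-1}(\jr^{-1}+q^{-1}),\qquad w_1\les q^{-1/2}w.
\end{equation}
We fix a smooth radial function $\chi$ with $\chi=0$ for $r\le1$ and $\chi=1$ for $r\ge2$.

Let $E$ be the forward solution operator for $\square$ on $\R^{1+4}$. In the spirit of \cite{LS}, we describe it by separating variables. For $0<r\le\infty$ set
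\begin{gather*}
\Phi(z)=\frac1{2^{3/2}\pi}\int_{-\pi}^\pi(z-1+\cos\theta)_+^{-1/2}\cos(\theta B)\,d\theta,\\
K(q,r,\rho)=\rho^{-3/2}\Phi(z),\qquad z-2=\Bigl(1+\frac q{2r}\Bigr)\Bigl(\frac q\rho-2\Bigr).
\end{gather*}
Note that $K=0$ for $\rho>r+q/2$.

\begin{lemma}\label{kernel}
If $G(p,\rho)=\rho^3F(p+\rho,\rho\,\cdot)$, then
\begin{equation}\label{rep}
r^{3/2}EF(t,r\,\cdot)=\int_1^q\int_0^\infty K(q-p,r,\rho)G(p,\rho)\,d\rho\,dp .
\end{equation}
For $q>0$ and $|\beta|\le1/4$,
\begin{gather}
\int_0^\infty\|K(q,r,\rho)\|\rho^\beta d\rho\les\frac r{r+q}\,q^{\beta-1/2},\label{K1}\\
\int_0^\infty\|K(q,r,\rho)-K(q,\infty,\rho)\|\rho^\beta d\rho\les(q/r)^{1/8}q^{\beta-1/2}.\label{K2}
\end{gather}
Finally, with $y=r/(t+\sqrt{t^2-r^2})$,
\begin{equation}\label{K3}
P(q,r):=\int_0^\infty K\,d\rho=\frac{r^{1/2}}{\sqrt{t^2-r^2}}\,B^{-1}y^B,\qquad\|\partial_qP\|\les\frac rt\,q^{-3/2}.
\end{equation}
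\end{lemma}

\begin{proof}
We have $r\Delta u=(\partial_r^2+r^{-1}\partial_r-r^{-2}B^2)(ru)$. On the eigenspace $B=j$, the function $ru\,e^{ij\theta}$ therefore solves the wave equation in the plane, with polar coordinates $(r,\theta)$ and source $rFe^{ij\theta}$. Poisson's formula gives \eqref{rep}.

Next, $\|\cos\theta B\|\le1$, and $\int_{-\pi}^\pi\cos(\theta B)\,d\theta=0$. Using the second fact when $z\ge4$, we get
\begin{equation}\label{Phi}
\|\Phi(z)\|\les\phi(z):=\langle z-2\rangle^{-3/2}\bigl(1+\log_+|z-2|^{-1}\bigr).
\end{equation}
In the same way, $\|\Phi'(z)\|\les\phi(z)/(z-2)$ for $z>2$.

Let $f_z(\theta)=(z-1+\cos\theta)_+^{-1/2}$. For $0<z<2$, the integral $\int f_z\,d\theta=2\int_0^1(s(1-s)(2-zs))^{-1/2}ds$ increases with $z$. If $z'<z$, then $f_z\le f_{z'}$ wherever $f_{z'}\neq0$. Hence, for $0<z'<z<2$,
\[
\|\Phi(z)-\Phi(z')\|\les\int_{z'<1-\cos\theta<z}f_z\,d\theta\les\Bigl(\frac{z-z'}{z'(2-z)}\Bigr)^{1/2}.
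\]

By homogeneity it suffices to prove \eqref{K1} and \eqref{K2} for $q=1$. Put $\zeta=1/r$. Changing variables from $\rho$ to $z$ bounds the left side of \eqref{K1} by a multiple of
\[
(1+\zeta/2)^{\beta-1/2}\int_0^\infty\phi(z)(z+\zeta)^{-\beta-1/2}dz\les(1+\zeta)^{-1}.
\]
In \eqref{K2} we may assume that $\zeta$ is small. With $z_\infty=1/\rho$ we have $z-z_\infty=\zeta(z_\infty-2)/2$. For $z_\infty\ge\zeta^{1/2}$, the preceding bounds give $\|\Phi(z)-\Phi(z_\infty)\|\les\zeta^{1/4}\phi(z_\infty)$. The remaining range contributes $O(\int_0^{\sqrt\zeta}s^{-3/4}ds)=O(\zeta^{1/8})$.

For \eqref{K3}, write
\[
K=\frac{r^{1/2}}{2\pi\rho}\int_{-\pi}^\pi\bigl(t^2-r^2-2\rho(t-r\cos\theta)\bigr)_+^{-1/2}\cos(\theta B)\,d\theta,
\]
and use $\int_\eta^\infty(c-b\rho)_+^{-1/2}\,d\rho/\rho=c^{-1/2}\log(4c/b\eta)+o(1)$ as $\eta\to0$. Terms independent of $\theta$ integrate to zero. Up to such a term, $-\log(t-r\cos\theta)$ equals $2\sum_{j\ge1}j^{-1}y^j\cos j\theta$. This gives the formula for $P$. The bound for $\partial_qP$ follows from $\partial_q(B^{-1}y^B)=-(t^2-r^2)^{-1/2}y^B$ and $\|y^B\|\le r/t$.
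\end{proof}

We record two consequences. In \eqref{rep} we have $\rho/(p+\rho)\le(t-p)/t$. So if $\|G(p,\rho)\|\le\frac\rho{p+\rho}\rho^\beta G_*(p)$, then
\begin{equation}\label{half}
r^{3/2}\|EF(t,r\,\cdot)\|\les\frac rt\int_1^qG_*(p)(q-p)^{\beta-1/2}dp.
\end{equation}
Also, \eqref{Phi} and $|z-2|\ge|q/\rho-2|$ give $\int_1^2\|K(q,r,\rho)\|d\rho\les\langle q\rangle^{-3/2}$. So if $G$ is supported in $1\le\rho\le2$ and $\|G\|\le p^{-b}$ with $0\le b\le3/2$, then
\begin{equation}\label{loc}
r^{3/2}\|EF(t,r\,\cdot)\|\les q^{-b}.
\end{equation}

We pass to the exterior domain by the cutoff method of \cite{ST}.

\begin{proposition}\label{ext}
Let $h$ be smooth for $t\le T$, and let it vanish on $\partial\Kob$ and for $t\le t_0$. Put $F=\square h$, and let $0<\kappa\le1/8$. For each $k$ there is a $k'$ such that $|F|_{k'}\le w^2t^\kappa$ implies
\[
|h|_k\les w_0q^{2\kappa},\qquad|h-\chi E(\chi F)|_k\les w_1q^{2\kappa},
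\]
uniformly in $T$. If moreover $F=0$ for $t\ge t_0+1$, then $|h|_k\les w_1$.
\end{proposition}

\begin{proof}
Let $h_0=E(\chi F)$. The operator $E$ commutes with $Z$, and $r^3w^2t^\kappa\le\frac rtq^{-1}(q^\kappa+r^\kappa)$. Thus \eqref{half} gives
\begin{equation}\label{free}
r^{3/2}\|Z^\alpha h_0(t,r\,\cdot)\|\les\frac rt\,q^{-1/2+2\kappa},\qquad r>0,\quad|\alpha|\le k'-4.
\end{equation}
The function $h_1=h-\chi h_0$ vanishes on $\partial\Kob$, and $\square h_1=(1-\chi^2)F-[\square,\chi]h_0$. This source is supported in $r\le2$ and is $O(t^{-3/2+2\kappa})$ together with its derivatives.

Split the source into pieces supported in $|t-j|\le1$. For the solution generated by one piece, use energy estimates when $t\le j+1$. For later times, apply \eqref{led} to its time derivatives and use elliptic regularity. For $r\le2$ we get
\[
|h_1|_{k+5}\les\sum_j\langle t-j\rangle^{-3/2}j^{-3/2+2\kappa}\les t^{-3/2+2\kappa}.
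\]
Now $\square(\chi h_1)$ is supported in $1\le r\le2$, so \eqref{loc} gives $|h_1|_k\les w_1q^{2\kappa}$.

For the last assertion, replace \eqref{free} by the classical bound $|Z^\alpha h_0|\les(tq)^{-3/2}$ and repeat the argument with $\kappa=0$.
\end{proof}

Derivatives decay better, as one sees by integrating along characteristics (compare \cite{Lin}). Write $\partial_\pm=\partial_t\pm\partial_r$.

\begin{lemma}\label{trans}
Let $0<\kappa\le1/8$, and suppose that $|h|_{k+2}\le w_0q^\kappa$ and $|\square h|_k\le w_0^2q^\kappa$ for $t\le T$. Then $|h'|_k\les w_1q^{2\kappa}$, and
\[
|\partial_+(r^{3/2}Z^\alpha h)|\les t^{-3/2+2\kappa},\qquad r\ge1,\quad|\alpha|\le k.
\]
\end{lemma}

\begin{proof}
For $r\le1$ the first bound is part of the hypothesis. For $r\ge1$, the function $V=r^{3/2}Z^\alpha h$ satisfies
\[
|\partial_+\partial_-V|=\bigl|r^{3/2}Z^\alpha\square h-r^{-2}(B^2-\tfrac14)V\bigr|\les r^{1/2}t^{-2}q^{-1+\kappa}+r^{-1}t^{-1}q^{-1/2+\kappa}.
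\]
Integration along outgoing rays from $r=1$ gives $|\partial_-V|\les q^{-3/2+2\kappa}$. On the incoming ray from $q=1$ the time stays in $[t/2,t]$, and integration along it gives $|\partial_+V|\les t^{-3/2+2\kappa}$. The other terms in $\partial Z^\alpha h$ are $O(r^{-1}|h|_{k+1})=O(w_1q^\kappa)$.
\end{proof}

The last estimate will give the upper bounds. It uses test functions of the kind introduced in \cite{YZ} and adapted to obstacles in \cite{ZH}. Let $\varphi_0$ be the harmonic function in $\Omega$ that vanishes on $\partial\Kob$ and tends to $1$ at infinity. Put $\mathcal N(t)=\int_\Omega u^2\varphi_0\,dx$.

\begin{lemma}\label{blow}
Given $c_0,c_1>0$, there are $\Theta>0$ and $L$ with the following property. Let $u$ be smooth on $[t_0,T)\times\overline\Omega$, vanish on $\partial\Kob$ and for $q\le1$, and have data bounded by $1$. Suppose that
\[
\square u\ge c_0u^2-H,\qquad\sup_t\|H(t)\|_{L^1}\le\Theta,
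\]
and that $\mathcal N\ge c_1$ on $[t_1/2,t_1]$, where $L\le t_1<T$. Then $T\le Lt_1$.
\end{lemma}

\begin{proof}
Let $\Psi(r)\approx\jr^{-3/2}e^r$ be the mean of $e^{x\cdot\omega}$ over $\omega\in S^3$. For $0\le\lambda\le1$ put $\varphi_\lambda=\Psi(\lambda r)-h_\lambda$, where $h_\lambda$ is the decaying solution of $\Delta h_\lambda=\lambda^2h_\lambda$ that equals $\Psi(\lambda r)$ on $\partial\Kob$. By the maximum principle, $0\le h_\lambda\le\Psi(\lambda r)$, and $h_\lambda\le\Psi(\lambda)r^{-2}$ for $r\ge1$. For $r\le2$ the same principle gives $\varphi_1\les\varphi_\lambda\les\varphi_0$, and Hopf's lemma gives $\varphi_0\les\varphi_1$. Hence $\varphi_\lambda\approx\varphi_0\Psi(\lambda r)$, uniformly in $\lambda$.

Let $I_\lambda(t)=\lambda^2e^{-\lambda t}\int u\varphi_\lambda\,dx$. Solving the ordinary differential equation for $\int u\varphi_\lambda\,dx$ gives
\[
I_\lambda(t)=O(\lambda)+\frac\lambda2\int_{t_0}^t\bigl(1-e^{-2\lambda(t-s)}\bigr)e^{-\lambda s}\int\varphi_\lambda\,\square u\,dx\,ds.
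\]
For $r\le s$ we have $e^{-\lambda s}\varphi_\lambda\les\langle\lambda s\rangle^{-3/2}$, so $H$ contributes $O(\Theta)$. Put $t_j=4^{j-1}t_1$ and $N_j=t_j^{-1}\int_{t_j/2}^{t_j}\mathcal N\,dt$ for $j\ge1$. It follows that
\[
I_{1/t_i}(t)\ge c(N_i-\eta)\quad\text{for }t\ge2t_i,\qquad\eta=C(\Theta+1/t_1).
\]
On the other hand, $|I_\lambda(t)|\les\int|u|\varphi_0e_\lambda\,dx$, where $e_\lambda=\lambda^{1/2}r^{-3/2}e^{-\lambda q}\mathbf 1_{q>0}$. Since $\int e_\lambda e_{\lambda'}\,dx\les\sqrt{\lambda\lambda'}/(\lambda+\lambda')$, Schur's test gives $\sum_iI_{1/t_i}(t)^2\les\mathcal N(t)$. Therefore
\[
N_j\ge y_j:=c\sum_{1\le i<j}(N_i-\eta)_+^2 .
\]
If $\eta$ is small in terms of $c_1$, then $y_2\ge cc_1^2/16\ge2\eta$. Consequently $y_{j+1}\ge y_j+cy_j^2/4$ for $j\ge2$, as long as $t_j<T$.

If $2t_j<T$, we test the inequality for $\square u$ against $\varphi_0\zeta^4$, where $\zeta=(1-t/2t_j)_+$. For $\Theta\le1$, the Schwarz inequality gives
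\[
\int\zeta^4\mathcal N\,dt\les t_j+t_j^{1/2}\Bigl(\int\zeta^4\mathcal N\,dt\Bigr)^{1/2}.
\]
Thus $y_j\le N_j\les1$, and this bounds $j$ in terms of $c_0$ and $c_1$.
\end{proof}

\section{A Riccati equation on the sphere}

In this section we study \eqref{ric}. We start with a criterion for blow-up.

\begin{lemma}\label{crit}
If $m$ is positive somewhere, then $S(m)<\infty$.
\end{lemma}

\begin{proof}
Suppose that $n$ is global. The function $I=\int n=\int B^{-1}n$ satisfies $I'=\|B^{-1}n\|_{L^2}^2\ge I^2/2\pi^2$, so $I\le0$ for all $\tau$. Hence $I'$ is integrable, and $B^{-1}n\to0$ in $L^2$ along a sequence of times. Since $m\le n(\tau)$, we conclude that $m\le0$.
\end{proof}

Let $|n|_*=\|B^{-1/2}n\|_{L^2}$. In the variables $\ell=|n|_*$, $\nu=n/\ell$ and $ds=\ell\,d\tau$, equation \eqref{ric} becomes
\begin{equation}\label{norm}
\nu_s=Y(\nu):=(B^{-1}\nu)^2-J(\nu)\nu,\qquad(\log\ell)_s=J(\nu):=\int_{S^3}(B^{-1}\nu)^3.
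\end{equation}
The kernel of $B^{-1}$ is $(2\pi^2)^{-1}|\omega-\omega'|^{-2}$. So if $\iota$ is a conformal map of $S^3$, then $n\mapsto|\iota'|^2\,n\circ\iota$ commutes with both flows and preserves $|\cdot|_*$ and $J$. The images of the constant equilibrium $\nu_c=(2\pi^2)^{-1/2}$ form the manifold
\[
\mathcal M=\bigl\{\nu_c(1-|b|^2)(1-b\cdot\omega)^{-2}:\ b\in\R^4,\ |b|<1\bigr\}.
\]
By the theorem of Chen, Li and Ou \cite{CLO} and of Li \cite{Li}, the positive continuous solutions of $h=|x|^{-2}*h^2$ on $\R^3$ are the translates and rescalings of a fixed multiple of $(1+|x|^2)^{-1}$. After stereographic projection, this says that $\mathcal M$ is the set of all positive zeros of $Y$.

\begin{proposition}\label{conv}
If $S(m)<\infty$, then $\nu(s)$ converges exponentially in $\Hs$ to some $\nu_\infty\in\mathcal M$. Moreover, $S$ is finite and $C^2$ in a neighborhood of $m$.
\end{proposition}

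\begin{proof}
\emph{Step 1: monotonicity.} By Sobolev's inequalities, $(B^{-1}n)^2$ is bounded in $H^{-1/2}$ by $C|n|_*^2$, in $L^2$ by $C|n|_*\|n\|_{L^2}$, in $H^1$ by $C\|n\|_{L^2}\|n\|_{H^1}$, and in $H^{j+1}$ by $C\|n\|_{H^j}^2$ for $j\ge1$. Hence $\ell$ is unbounded if $S(m)<\infty$.

The quantity $J$ is bounded, and $J_s=3|\nu_s|_*^2$. It follows that $s$ runs over $[0,\infty)$, that $J$ increases to a limit $J_\infty>0$, and that $\ell=e^{(J_\infty+o(1))s}$. As $|\nu_{ss}|_*$ is bounded, we also have $|\nu_s|_*\to0$.

\emph{Step 2: $n$ becomes positive.} Let $d(s,\lambda)=|\mathbf 1_{B>\lambda}\nu(s)|_*$. Split $h=B^{-1}\nu$ as $h_1+h_2$, with $h_1=\mathbf 1_{B>\lambda}h$. Then $J\nu=h_1^2+h_2(h+h_1)-\nu_s$, and
\[
|h_1^2|_*\les d(s,\lambda)^2,\qquad\|h_2(h+h_1)\|_{L^2}\les\|h_2\|_{L^6}\les\lambda^{1/2}.
\]
So for $L>1$,
\[
J\,d(s,L\lambda)\le C\,d(s,\lambda)^2+CL^{-1/2}+|\nu_s|_*.
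\]
Fix $\eta\le1/2$ small, and then $L$ large. For large $s$, the bound $d(s,\lambda)\le\eta$ implies $d(s,L\lambda)\le\eta/2$. Given $s_1$, it therefore implies that $d(\cdot,L\lambda)\le\eta$ on $[s,s+s_1]$, once $s$ is large enough. Iterating, we find that $\|h(s)\|_{L^2}^2\ge c(s_1)L^{-s/s_1}$ for large $s$. Since $s_1$ is arbitrary, $\|h\|_{L^2}\ge e^{-o(s)}$.

Now $n-m\ge0$, and $(\int n)_s=\ell\|h\|_{L^2}^2$. The kernel of $B^{-1}$ is bounded below, so $B^{-1}n\ge e^{(J_\infty-o(1))s}$ everywhere. Hence $n_s=\ell^{-1}(B^{-1}n)^2\to\infty$ uniformly, and $n$ is eventually positive.

\emph{Step 3: a Harnack inequality.} We adapt Ye's reflection argument for the Yamabe flow \cite{Ye}. Restart the flow at a time when $n>0$, and let $C_0=\sup|\nabla\log n|$ at that time. Given a pair of poles, use coordinates $(y,\theta)\in\R\times S^2$ in which the metric is $\operatorname{sech}^2y\,(dy^2+d\theta^2)$. Then $\tilde n=n\operatorname{sech}^2y$ solves
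\[
\partial_\tau\tilde n=\Bigl(\frac1{4\pi^2}\iint\frac{\tilde n(y',\theta')\,dy'd\theta'}{\cosh(y-y')-\theta\cdot\theta'}\Bigr)^2.
\]
The kernel is a decreasing function of $|y-y'|$. So the right side maps into itself the closed convex cone defined by
\[
0\le\tilde n(y_0+z,\theta)\le\tilde n(y_0-z,\theta)\quad\text{for all }z\ge0,\ \theta\in S^2.
\]
By Picard iteration, the flow preserves this cone.

Initially $\partial_y\log\tilde n\le C_0\operatorname{sech}y-2\tanh y$. If $y_0$ is large in terms of $C_0$, the integral of the right side over $[y_0-z,y_0+z]$ is negative for every $z>0$. Indeed, the integrand is negative when $z\le y_0/2$, and otherwise the integral is at most $\pi C_0-2\log\cosh y_0$. Thus $\tilde n$ lies in the cone at all later times, and $\partial_y\tilde n(y_0,\theta)\le0$. The poles are arbitrary, so $|\nabla\log n|\le2\sinh y_0$.

\emph{Step 4: convergence.} Since $|\nu|_*=1$, Step 3 shows that, for large $s$, $\nu$ is bounded in $C^1$ and bounded below by a positive constant. Apply Duhamel's formula to $\nu_s+J\nu=(B^{-1}\nu)^2$, where $J\ge J_\infty/2$. We find successively that $\nu$ is bounded in $H^2$, $H^3$ and $H^4$, and that the Duhamel term is bounded in $H^5$. So the orbit has a limit point $\nu_\infty$ in $\Hs$. It is a positive zero of $Y$, and hence lies in $\mathcal M$.

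At the constant equilibrium, $DY(\nu_c)$ acts on harmonics of degree $j$ as multiplication by $-2\nu_c$ if $j=0$, and by $\nu_c(1-j)/(1+j)$ if $j\ge1$. It is therefore self-adjoint, its kernel is the tangent space of $\mathcal M$, and the rest of its spectrum lies in $(-\infty,-\nu_c/3]$. By conformal invariance the same is true at $\nu_\infty$, for an equivalent inner product on $\Hs$. Under these conditions, the principle of linearized stability for manifolds of equilibria \cite{PSZ} says that $\nu_\infty$ is stable and that nearby orbits converge exponentially to equilibria. This proves the first claim.

\emph{Step 5: smoothness.} Using the same inner product, choose a ball $\mathcal U$ about $\nu_\infty$ in which all functions are bounded below by a positive constant and
\begin{equation}\label{diss}
J\ge\tfrac34J_\infty,\qquad\langle DY(\nu)z,z\rangle\le\eta\langle z,z\rangle,\qquad\eta=J_\infty/8.
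\end{equation}
Orbits starting near $m/|m|_*$ stay in $\mathcal U$ after a fixed time. By \eqref{diss}, their first and second derivatives with respect to the initial value are $O(e^{\eta s})$ and $O(e^{2\eta s})$. We may therefore differentiate twice in
\[
S(m)=|m|_*^{-1}\int_0^\infty\exp\Bigl(-\int_0^sJ(\nu)\,ds'\Bigr)ds.\qedhere
\]
\end{proof}

Next we add a bounded homogeneous cubic map $\mathcal C:\Hs\to\Hs$ to the equation. Since $S$ is homogeneous of degree $-1$, the function
\[
\gamma(n)=S(n)\,DS(n)\,\mathcal C(n)
\]
is homogeneous of degree $0$. From now on we write $\bar n(\tau)=\ep^2+\sup_{[0,\tau]}\|n\|$.

\begin{proposition}\label{pert}
Let $S(m)<\infty$, let $\nu_\infty$ be as above, and let $m_1\in\Hs$. Fix a sufficiently small $\delta_0>0$. Suppose that $n(0)=\ep^2m+\ep^3m_1+O(\ep^4)$ and that
\begin{equation}\label{ode}
n'=(B^{-1}n)^2+\mathcal C(n)+O(\bar n^4+\ep^4e^{-\tau/25})
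\end{equation}
as long as $\|n\|\le\delta_0$. Then, as $\ep\to0$, the norm $\|n\|$ first reaches $\delta_0$ at a time
\[
\tau_1=S(m)\ep^{-2}+\bigl(DS(m)m_1\bigr)\ep^{-1}+2\gamma(\nu_\infty)\log(1/\ep)+O(1).
\]
Moreover, $n(\tau_1)\ge c\delta_0$ on $S^3$, with $c>0$ independent of $\delta_0$.
\end{proposition}

\begin{proof}
Define $\ell$, $\nu$ and $s$ as before, and let $\nu^0$ be the solution of \eqref{norm} starting at $m/|m|_*$. As long as $\bar n\les\ell$, the equations \eqref{norm} hold with errors $O(\ell+\ep^4\ell^{-2}e^{-\tau/25})$. The second error has integral $O(\ep^2)$ in $s$.

Fix $s_0>0$ such that $\nu^0$ stays in the concentric ball of half the radius of $\mathcal U$ for $s\ge s_0$. On $[0,s_0]$, Gronwall's inequality gives $\ell\approx\bar n\approx\ep^2$ and $\nu=\nu^0+O(\ep)$.

For $s\ge s_0$ we have $\tau\gtrsim\ep^{-2}$, and we argue by continuity. While $\nu\in\mathcal U$, $\|n\|\le\delta_0$ and $\bar n\les\ell$, we have $(\log\ell)_s\ge J_\infty/2$. Thus $\ell$ increases, which preserves $\bar n\les\ell$. Also $\int\ell\,ds\les\delta_0$ and $e^{\eta s}\les\ep^{-1/2}$. By \eqref{diss},
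\[
\|\nu-\nu^0\|\les\ep e^{\eta s}+\int_0^se^{\eta(s-s')}\ell(s')\,ds'\les\ep^{1/2}+\ell.
\]
So $\nu$ stays in $\mathcal U$ until $\|n\|=\delta_0$, and this happens at some $s=O(\log1/\ep)$. The last claim of the proposition follows. So does the bound $\int\|\nu-\nu_\infty\|\,ds\les1$, the integral being taken up to that moment.

By Proposition \ref{conv}, $S$ is positive and has two bounded derivatives near the compact closure of the orbit $\nu^0$. Hence $X(\tau)=S(n(\tau))$ is comparable to $1/\ell$. Since $DS(n)(B^{-1}n)^2=-1$, we have
\[
X'=-1+\gamma(\nu)/X+O(\ell^2+e^{-\tau/25}).
\]
Therefore
\[
\bigl(X+\gamma(\nu_\infty)\log X\bigr)'=-1+O\bigl(\ell\|\nu-\nu_\infty\|+\ell^2+e^{-\tau/25}\bigr).
\]
As $\ell\,d\tau=ds$, the error has bounded integral over $[0,\tau_1]$. To finish, note that $X(\tau_1)\approx1/\delta_0$ and that $X(0)=\ep^{-2}S(m+\ep m_1+O(\ep^2))$.
\end{proof}

\section{Reduction to a Volterra equation}

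We return to \eqref{eq}, with data that are $O(\ep)$ in $H^{N+1}\times H^N$. We use the standard local theory \cite{KSS,ST}. The solution exists on $[t_0,t_0+2]$ and is $O(\ep)$ there in $H^{N+1}$. It vanishes for $q\le1$, and it can be continued as long as $|u|+|u'|$ is small and a sufficiently high Sobolev norm is bounded.

Throughout this section we assume that $T\ge t_0+2$ and that
\begin{equation}\label{boot}
|u|_2\le w\min(\delta_1,\ep^{3/4}t^\kappa),\qquad t_0\le t\le T.
\end{equation}
No constant will depend on $T$ or $\ep$. A plus sign in an exponent stands for $+C\kappa$, with $C$ an absolute constant. We fix $\kappa>0$ so small that $C\kappa<1/100$ wherever this occurs.

Proposition \ref{ext} and Lemma \ref{trans} lose a fixed number of derivatives, and we use them a fixed number of times. We therefore let $k$ denote an index that is as large as the later steps require. We then choose $N$ large, and after that $\delta_1$ small.

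\begin{lemma}\label{energy}
We have $|u|_k\les\ep^{3/4}wt^{2\kappa}$.
\end{lemma}

\begin{proof}
Let $\square_u=\square-\sum b^{ij}(u,u')\partial_i\partial_j$. Divide the slab $\Sigma_t=[t-1,t]\times\Omega$ into the cells $r\le2$ and $j\le r\le j+1$, $j\ge2$. In polar coordinates the latter are copies of $[0,1]^2\times S^3$, on which $|\cdot|_N$ is uniformly equivalent to the sum of all derivatives of order at most $N$. On each cell $U$, Moser's product and commutator inequalities give
\[
\|\square_uZ^\alpha u\|_{L^2(U)}\les\sup_U|u|_2\cdot\bigl\||u|_N+|u'|_N\bigr\|_{L^2(U)},\qquad|\alpha|\le N.
\]
Functions vanishing for $q\le1$ obey the Hardy inequalities $\|h/\jr\|_{L^2(\Omega)}+\|h/q\|_{L^2(\Omega)}\les\|\nabla_xh\|_{L^2(\Omega)}$; for the second, compare \cite{Lin}. No boundary condition is needed, since they follow from integration by parts in $r\ge1$ and Poincar\'e's inequality in $r\le2$. By \eqref{wts} and \eqref{boot},
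\[
\|\square_uZ^\alpha u\|_{L^2(\Sigma_t)}\les\delta_1t^{-1}E_Z(t),\qquad E_Z(t)=\bigl\||u'|_N\bigr\|_{L^2(\Sigma_t)}.
\]
Using unit cubes instead, we get the same bound with $\partial$ in place of $Z$, where $E_\partial$ is defined with translations only. We also get $\|\partial^\alpha Q\|_{L^2(\Sigma_t)}\les\delta_1E_\partial(t)$ for $|\alpha|<N$.

Elliptic regularity now gives $E_\partial(t)\les\sum_{j\le N}\|\partial_t^ju'\|_{L^2(\Sigma_t)}$. The derivatives of the coefficients of $\square_u$ are $O(\delta_1/t)$. Hence the energy inequality for the functions $\partial_t^ju$, together with Gronwall's inequality, gives $E_\partial\les\ep t^{C\delta_1}\le\ep t$.

Next apply the energy inequality to $\chi Z^\alpha u$. The commutator with $\chi$ is controlled by $E_\partial$, and we get $E_Z\les\ep t^3$. By the inequalities of Hardy and Sobolev, $|u|_{N-3}\les\ep t^4\les\ep wt^6$. If $N$ is large, interpolation on each cell between this bound and \eqref{boot} proves the lemma.
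\end{proof}

Let $\vartheta(t)$ be a smooth function that vanishes for $t\le t_0+1/2$ and equals $1$ for $t\ge t_0+1$. Write
\[
[\square,\vartheta]u=\ep H_1+\ep^2H_2+\ep^3H_3,
\]
where the $H_j$ are bounded in $C^k$ and vanish for $t\ge t_0+1$. For part (i) of Theorem \ref{thm2} we simply take $H_2=H_3=0$. Under \eqref{data}, linear energy estimates give an expansion of $u$ to second order in $\ep$ on $[t_0,t_0+1]$. In that case we take $H_1=[\square,\vartheta]u_L$ and $H_2$ independent of $\ep$.

Let $u_1$ be the forward Dirichlet solution of $\square u_1=H_1$, and set
\[
v=\vartheta u-\ep u_1,\qquad F=\square v=\vartheta Q+\ep^2H_2+\ep^3H_3.
\]
Proposition \ref{ext} gives $|u_1|_k\les w_1$. Together with Lemma \ref{energy}, it gives $|v|_k\les\ep^{3/2}w_0q^+$, so that $|u|_k\les\ep w_0q^+$. Applying it once more, and then Lemma \ref{trans}, we obtain
\begin{equation}\label{soft}
|F|_k\les\ep^2w_0^2q^+,\qquad|v|_k\les\ep^2w_0q^+,\qquad|v'|_k+|v-\chi E(\chi F)|_k\les\ep^2w_1q^+.
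\end{equation}
In particular,
\begin{equation}\label{small}
\sum_{1\le|\alpha|\le4}\|\partial^\alpha u(t)\|_{L^2}\les\ep,\qquad t\le T.
\end{equation}

We now pass to self-similar variables. Put
\[
\tau=\log q,\qquad\xi=r/q,\qquad W(\tau,\xi)=q^{1/2}r^{3/2}(\chi v)(t,r\,\cdot).
\]
Let $\mathcal X$ be the space of functions $W:(0,\infty]\to\Hs$ with norm
\[
\|W\|_{\mathcal X}=\sup_\xi\,(1+\xi^{-1/2})\|W(\xi)\|+\sup_{1\le\xi<\infty}\xi^{1/16}\|W(\xi)-W(\infty)\|.
\]
Define
\[
(\Pi n)(\xi)=P(1,\xi)n,\qquad(\mathcal L_sG)(\xi)=\int_0^\infty K(1-e^{-s},\xi,\rho)G(e^s\rho)\,d\rho.
\]
By Lemma \ref{kernel}, $\Pi:\Hs\to\mathcal X$ is bounded, and $(\Pi n)(\infty)=2^{-1/2}B^{-1}n$.

\begin{proposition}\label{volt}
There are $M\in\Hs$ and $\mathcal E:[0,\infty)\to\mathcal X$, with $\|M\|\les\ep^2$ and $\|\mathcal E(\tau)\|_{\mathcal X}\les\ep^2e^{-\tau/16}$, such that
\begin{equation}\label{V}
W(\tau)=\Pi M+a\int_0^\tau\mathcal L_s\bigl(W(\tau-s)^2\bigr)\,ds+\mathcal E(\tau)
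\end{equation}
at all points where $t=e^\tau(1+\xi)\le T$. Under \eqref{data}, there is an $m_1\in\Hs$, independent of $\ep$ and $T$, such that
\begin{equation}\label{M}
M=\ep^2m_0+\ep^3m_1+O(\ep^4+\ep^2T^{-1/5}).
\end{equation}
\end{proposition}

\begin{proof}
Write $\chi F=a(\chi v)^2+F_1$. By \eqref{rep} and the homogeneity of $K$, the integral term in \eqref{V} is $q^{1/2}r^{3/2}E(a\chi^2v^2)$.

For $r\ge2$ and $t\ge t_0+1$, each term of $F_1$ is cubic, or contains $u_1$, or contains a derivative of $v$. Elsewhere $w_0\approx w_1$. Hence $|F_1|_k\les\ep^2w_0w_1q^+$, and $G(p,\rho)=\rho^3F_1(p+\rho,\rho\,\cdot)$ satisfies
\begin{equation}\label{G1}
\|G(p,\rho)\|\les\ep^2\frac\rho{p+\rho}\,p^{-2+}.
\end{equation}
We also have $\|\partial_\rho G\|\les\ep^2p^{-1/2}(p+\rho)^{-3/2+}$. For the quadratic terms this follows from Lemma \ref{trans}, applied to $u_1$ and $v$. For the cubic terms, and where the cutoffs vary, it follows directly from \eqref{soft}. Integrating in $\rho$ and taking the geometric mean with \eqref{G1}, we get
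\begin{equation}\label{G2}
\|G(p,\rho)-G(p,T-p)\|\les\ep^2p^{-5/4}(p+\rho)^{-1/5},\qquad\rho\le T-p.
\end{equation}

Set $M=\int_1^TG(p,T-p)\,dp$, and consider \eqref{rep} for $F_1$. The range $p\ge q/2$ is estimated by \eqref{half} and \eqref{G1}. In the range $p\le q/2$, we first replace $G(p,\rho)$ by $G(p,T-p)$, using \eqref{G2} and \eqref{K1} with $\beta=-1/5$. We then replace $P(q-p,r)$ by $P(q,r)$, using \eqref{K3}. Finally we extend the integral to $p\le T$, using \eqref{G1}. The result is
\[
\|r^{3/2}EF_1-P(q,r)M\|\les\ep^2(r/t)\,q^{-7/10}.
\]
In addition, $r^{3/2}\|\chi v-E(\chi F)\|\les\ep^2(r/t)^{1/2}q^{-1+}$. This follows from \eqref{soft} when $r\ge2$, and from \eqref{soft} and \eqref{free} when $r\le2$. So \eqref{V} holds with
\[
\|\mathcal E(\tau,\xi)\|\les\ep^2\min(\xi,1)^{1/2}e^{-\tau/5}.
\]

For $1\le\xi\le\xi'$, each of the other three terms in \eqref{V} varies by $O(\ep^2q^+\xi^{-1/8})$ between $\xi$ and $\xi'$. For $W$ this follows from Lemma \ref{trans}, and for the remaining two from \eqref{K2}. Taking a geometric mean again, we see that $\mathcal E$ varies by $O(\ep^2e^{-\tau/16}\xi^{-1/16})$. We extend $\mathcal E$ beyond $t=T$ so that it is constant in $\xi$, and put $\mathcal E(\tau)=0$ for $\tau\ge\log T$. It then has the stated bound in $\mathcal X$.

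To prove \eqref{M}, let $u_2$ be the forward Dirichlet solution of $\square u_2=H_2+\vartheta Q_2(u_L,u_L',u_L'')$. Then $|\square(v-\ep^2u_2)|_k\les\ep^3w_0^2q^+$. By Proposition \ref{ext}, $|u_2|_k\les w_0q^+$ and $|v-\ep^2u_2|_k\les\ep^3w_0q^+$. Denote by $Q_2[\cdot,\cdot]$ the symmetric bilinear form of $Q_2$. At time $T$, for $r\ge2$, we obtain
\[
F_1=\ep^2Q_2[u_1,u_1]+2\ep^3Q_2[u_1,u_2]+O(\ep^4w_0w_1q^++\ep^3w_0^3q^+).
\]
The error terms and the region $r\le2$ contribute $O(\ep^4+\ep^2T^{-3/2})$ to $M$. The functions $u_1$ and $u_2$ are global and independent of $\ep$. The proofs of \eqref{G1} and \eqref{G2} apply to $\chi Q_2[u_1,u_j]$, and show that $\int\chi Q_2[u_1,u_j](T,r\,\cdot)\,r^3dr$ converges at the rate $T^{-1/5}$. The two limits are $m_0$ and, by definition, $m_1/2$.
\end{proof}

\section{The lifespan in 4-dimensions}

We first separate the part of \eqref{V} that has a long memory. Define
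\[
\mathcal R_s(W_1,W_2)=\mathcal L_s(W_1W_2)-\Pi\bigl(W_1(\infty)W_2(\infty)\bigr).
\]

\begin{lemma}\label{mem}
The norm of $\mathcal R_s:\mathcal X\times\mathcal X\to\mathcal X$ is $O\bigl((1+s^{-1/2})e^{-s/16}\bigr)$.
\end{lemma}

\begin{proof}
Let $W_1$ and $W_2$ have norm one, and put $G=W_1W_2$. Then $\|G(\xi)\|\les\min(\xi,1)$ and $\|G(\xi)-G(\infty)\|\les\xi^{-1/16}$.

If $s\le1$, the kernel of $\mathcal L_s$ is supported in $\rho\le\xi+s$. So \eqref{K1} gives $\|\mathcal L_sG(\xi)\|\les s^{-1/2}\min(\xi,1)$, and \eqref{K2} controls the second part of the norm.

If $s\ge1$, then \eqref{K1} and \eqref{K2} with $\beta=-1/16$ give $\|\mathcal L_s(G-G(\infty))\|_{\mathcal X}\les e^{-s/16}$. What remains is $(P(1-e^{-s},\xi)-P(1,\xi))G(\infty)$. By \eqref{K3} this is $O(e^{-s}\min(\xi,1))$, and by \eqref{K2} it is within $O(\xi^{-1/8})$ of its value at infinity. Its norm in $\mathcal X$ is therefore $O(e^{-s/2})$.
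\end{proof}

Equation \eqref{V} is equivalent to the system
\begin{equation}\label{sys}
\begin{gathered}
W(\tau)=\Pi n(\tau)+a\int_0^\tau\mathcal R_s\bigl(W(\tau-s),W(\tau-s)\bigr)ds+\mathcal E(\tau),\\
n'(\tau)=aW(\tau,\infty)^2,\qquad n(0)=M.
\end{gathered}
\end{equation}
We solve it for all $\xi\in(0,\infty]$. Let $\delta_0$ be small. If $\|n\|\le2\delta_0$, then by Lemma \ref{mem} the first equation is solved by contraction. Its solution is a Lipschitz function of the past values of $n$, and $\|W(\tau)\|_{\mathcal X}\les\bar n(\tau)$. Picard iteration then solves the second equation up to the first time $\tau_1\le\infty$ at which $\|n\|=\delta_0$.

This solution agrees with the function $W$ of \S4 where $t\le T$ and $\tau\le\tau_1$. Indeed, \eqref{V} involves only earlier times $t$. By \eqref{K1}, the supremum $d(\tau)$ of the difference over that region satisfies $d(\tau)\le C\int_0^\tau(1+s^{-1/2})d(\tau-s)\,ds$, and so it vanishes.

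Since $\|n'\|\les|a|\bar n^2$, for small $\delta_0$ we have
\begin{equation}\label{crude}
\bar n(\tau)\les\ep^2e^{\kappa\tau},\qquad\tau_1\ge c\ep^{-2},\qquad\text{and }\tau_1=\infty\text{ if }a=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(i)}]
Suppose that \eqref{boot} holds and that $\log T\le\tau_1$. For $r\ge2$, the bound for $W$ shows that $v$ and its rotational derivatives of order at most two are $O(\bar n(\log q)w)$. By \eqref{soft} and \eqref{wts}, all other terms in $|u|_2$ are $O(\ep w)$, as is $|u|_2$ itself for $r\le2$. By \eqref{crude}, if $\delta_0$ is small compared with $\delta_1$, then \eqref{boot} holds with half its right side.

Let $T_*$ be the supremum of the times $T$ for which the solution exists and \eqref{boot} holds. By Lemma \ref{energy} and the local theory, either $T_*=\infty$, or the choice $T=T_*$ gives $\log T_*>\tau_1$. Part (i) now follows from \eqref{crude}.
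\end{proof}

For part (ii), note that $a\ne0$. Replacing $u$ by $au/2$ replaces $a$ by $2$ and $m_0$ by $am_0/2$. We assume from now on that $a=2$, so that $S_0=S(m_0)$.

From \eqref{sys} and $\|n'\|\les\bar n^2$ we get
\[
\|W(\tau-s)-\Pi n(\tau)\|_{\mathcal X}\les(1+s)\bar n(\tau)^2+\ep^2e^{-(\tau-s)/16}.
\]
Substitute this back into \eqref{sys}, and put $\mathcal R=\int_0^\infty\mathcal R_s\,ds$. Using \eqref{crude}, we find that
\begin{equation}\label{Wexp}
W=\Pi n+2\mathcal R(\Pi n,\Pi n)+O(\bar n^3+\ep^2e^{-\tau/20}).
\end{equation}
Since $n'=2W(\tau,\infty)^2$, the function $n$ satisfies \eqref{ode} with
\[
\mathcal C(n)=2^{5/2}(B^{-1}n)\,\mathcal R(\Pi n,\Pi n)(\infty).
\]
This cubic map does not depend on $\Kob$, on $Q$ or on the data.

\begin{lemma}\label{coef}
We have $\mathcal C(1)=-2$, and hence $\gamma(\nu_c)=2$.
\end{lemma}

\begin{proof}
All the functions below are constant on $S^3$, so $B=1$. Let $G=(\Pi1)^2$, and take $y$ as in \eqref{K3}, with $q=1$ and $r=\xi$. Then
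\[
\xi=\frac{2y}{(1-y)^2},\qquad2G=\frac{4y^3}{(1+y)^2}.
\]
For $\mu>0$ put $c(\mu)=\int_0^\infty e^{-\mu s}(\mathcal L_sG)(\infty)\,ds$. As $\mu\to0$,
\begin{equation}\label{cmu}
c(\mu)=2^{-3/2}\mu^{-1}+\mathcal R(\Pi1,\Pi1)(\infty)+o(1).
\end{equation}
By homogeneity,
\[
c(\mu)q^{\mu-1/2}=\int_0^q\int_0^\infty K(q-p,\infty,\rho)\,p^{\mu-1}G(\rho/p)\,d\rho\,dp.
\]
We multiply this by $e^{-q}$ and integrate. The definition of $\Phi$ gives $\int_0^\infty e^{-q}K(q,\infty,\rho)\,dq=\sqrt{\pi/2}\,e^{-\rho}I_1(\rho)/\rho$, where $I_1$ is the modified Bessel function. Thus
\[
\Gamma(\mu+\tfrac12)\,c(\mu)=2^{-3/2}\sqrt\pi\iint p^{\mu-1}e^{-p-\rho}\,\frac{I_1(\rho)}\rho\,2G(\rho/p)\,d\rho\,dp.
\]
Recall that $\int_0^\infty e^{-b\rho}I_1(\rho)\,d\rho/\rho=b-\sqrt{b^2-1}$ for $b\ge1$. This equals $y$ when $b=1+1/\xi$.

If $2G$ is replaced by $1$, the double integral is $\Gamma(\mu)$. As $\mu\to0$, the remainder tends to
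\[
\int_0^\infty(2G-1)\,y\,\frac{d\xi}\xi=-\int_0^1\frac{4y^2+3y+1}{1+y}\,dy=-1-2\log2.
\]
Since $\sqrt\pi\,\Gamma(\mu)/\Gamma(\mu+\frac12)=\mu^{-1}+2\log2+o(1)$, we obtain $c(\mu)=2^{-3/2}(\mu^{-1}-1)+o(1)$. Comparison with \eqref{cmu} gives $\mathcal C(1)=-2$. Finally, $S(n)=1/n$ for positive constants $n$, so $\gamma(\nu_c)=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(ii)}]
Let $S_1=DS(m_0)m_1$, and let $\nu_\infty$ be the limit attached to $m_0$ by Proposition \ref{conv}. We first prove the result with $\Lambda_\ep$ replaced by
\[
\tilde\Lambda_\ep=\ep^{-2\gamma(\nu_\infty)}\exp(S_0\ep^{-2}+S_1\ep^{-1}).
\]

\emph{The lower bound.} Take $T=\min(T_*,\exp(\ep^{-3}))$. Then $\log T\ge c\ep^{-2}$, so the error in \eqref{M} is $O(\ep^4)$. By Proposition \ref{pert}, $t_1=e^{\tau_1}$ is comparable to $\tilde\Lambda_\ep$. Whichever value $T$ takes, we have $t_1<T$. So \eqref{small} gives $T_\ep\ge T_\ep^\delta\gtrsim\tilde\Lambda_\ep$, for any fixed $\delta$ and small $\ep$.

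\emph{The upper bound.} Let $t_1/2\le t\le t_1$ and $t/4\le r\le t/2$. Then $|\tau-\tau_1|\le2$, and \eqref{Wexp} gives $W(\tau)=\Pi n(\tau_1)+O(\delta_0^2)$. We know that $n(\tau_1)\ge c\delta_0$, and $\ep u_1=O(\ep t^{-3})$ in this region. If $\delta_0$ is small, the spherical mean of $u$ is therefore at least $c'\delta_0t^{-2}$ there. Hence $\mathcal N\ge c_1$ on $[t_1/2,t_1]$, with $c_1>0$ independent of $\ep$.

Before time $T_\ep^\delta$, Sobolev's inequality gives $|u|+|u'|\les\delta$. For small $\delta$ it follows that
\[
Q\ge u^2-H,\qquad H=C(|u'|^2+|u''|^2),\qquad\|H(t)\|_{L^1}\les\delta^2.
\]
If $\delta$ is small in terms of $c_1$, Lemma \ref{blow} gives $T_\ep^\delta\le Lt_1$. If $aQ\ge c_0u^2$, the lemma applies with $H=0$ during the whole lifespan and gives $T_\ep\le Lt_1$.

\emph{The power of $\ep$.} It remains to show that $\gamma=2$ on all of $\mathcal M$. Since $\mathcal C$ is the same for every problem, we can do this with an example. Take $\Kob=\emptyset$ and $Q=2u^2$, and use the original time variable. Let $u$ have data $(\ep f,0)$, where $f\in C_0^\infty(\R^4)$ is radial and nonzero. If $\psi(q)$ is the radiation field of $u_L$, then $m_0=2\int\psi^2dq$ is a positive constant.

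Let $\tilde u$ be the image of $u$ under a Lorentz boost with velocity $b$. It solves the same equation, and its data are compactly supported and satisfy \eqref{data}. On the support $|x|\le R+|t|$, the two time coordinates satisfy $1+|t|\approx1+|\tilde t|$. The two lifespans are therefore comparable.

The radiation field of the boosted linear solution is $e_b^{-3/2}\psi(q/e_b)$, where $e_b=(1-b\cdot\omega)/\sqrt{1-|b|^2}$. So $\tilde m_0=e_b^{-2}m_0$, which is a multiple of the equilibrium $\nu_b\in\mathcal M$ with parameter $b$. We have just shown that the logarithm of each lifespan is a linear combination of $\ep^{-2}$, $\ep^{-1}$ and $\log(1/\ep)$, up to $O(1)$. The two sets of coefficients must agree. Hence $\gamma(\nu_b)=\gamma(\nu_c)=2$ by Lemma \ref{coef}, and $\tilde\Lambda_\ep=\Lambda_\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(iii)} and Theorem \ref{thm1}]
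The first assertion of (iii) is Lemma \ref{crit}. The proof of \eqref{M}, applied to $Q=u^2$, shows that $\|u_L(t)\|_{L^2}^2$ has a limit as $t\to\infty$. This limit equals the time average. By the spectral theorem for the Dirichlet Laplacian, it is
\[
\mathcal I=\tfrac12\bigl(\|f\|_{L^2}^2+\|(-\Delta)^{-1/2}g\|_{L^2}^2\bigr),
\]
where the second norm is finite by Hardy's inequality. For $Q=u^2$ we thus have $\int m_0=\mathcal I>0$ whenever $(f,g)\neq0$. Theorem \ref{thm1} now follows from part (ii).

For general $Q$ with $a\ne0$, take $g=0$. The energy and elliptic estimates give
\[
a\int m_0\ge\tfrac12a^2\mathcal I-C\|\nabla f\|_{H^1}^2.
\]
This is positive if $f=f_0(x/\lambda)$, where $f_0\ne0$ is supported in $1<|x|<2$ and $\lambda$ is large.
\end{proof}

\section{Some remarks and remaining questions}

When $\Kob$ is empty or a ball centered at the origin, and $f$ and $g$ are radial, the function $m_0$ for $Q=u^2$ is constant. The leading constant in Theorem \ref{thm1} is then
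\[
S_0=\frac{8\pi^2}{\|f\|_{L^2}^2+\|(-\Delta)^{-1/2}g\|_{L^2}^2}.
\]
For other obstacles and data, the differential inequality in the proof of Lemma \ref{crit} shows that this expression is an upper bound for $S_0$.

Two questions are not settled here. We do not prove that $T_\ep/\Lambda_\ep$ has a limit in Theorem \ref{thm1}. We also do not determine the lifespan when $a\ne0$ and $S_0=\infty$, beyond the bound in Theorem \ref{thm2}(i). By Lemma \ref{crit}, that case can occur only if $am_0\le0$ in every direction.

\end{document}
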